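\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\U{\mathbb{U}}
\def\A{\mathbb{A}}
\def\M{\mathbb{M}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\II{\mathrm{i}}
\def\wh{\widehat}
\def\ov{\overline}
\def\fd{\mathfrak{d}}
\def\ee{\mathcal{E}}
\def\nn{\mathcal{N}}
\def\one{\mathbf{1}}

\title{Fractional Brownian fluctuations of the area of spheres\\ in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\gamma\in(0,2)$, we determine how the area of a sphere in the $\gamma$-quantum cone varies with the radius. If $d_\gamma$ is the dimension of the cone, the local fluctuations are those of a fractional Brownian motion with index $(d_\gamma-1)/2$ (an integrated one when this index exceeds $1$), multiplied by the square root of the area. The area is continuously differentiable exactly when $d_\gamma>3$, and its derivative is a semimartingale only in the case of the Brownian plane.
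\end{abstract}

\section{Introduction}

For $\gamma\in(0,2)$, the $\gamma$-quantum cone is the scale invariant surface that describes Liouville quantum gravity (LQG) near a typical point \cite{DMS}. It consists of the complex plane, marked at $0$ and equipped with a random metric $D$ \cite{DDDF,GM} and a random measure $\mu$ \cite{DS}. Its Hausdorff dimension $d=d_\gamma$ is a continuous and strictly increasing function of $\gamma$ with values in $(2,5)$, see \cite[Theorem 1.2]{DG} and \cite{GP}. For $\gamma=\sqrt{8/3}$ one has $d=4$, and up to normalization the cone is the Brownian plane \cite{MS,GM}.

The object of this article is the profile of distances
$$\Gamma(A):=\mu(\{x\in\C: D(0,x)\in A\}),\qquad A\subset(0,\infty).$$
If $\Gamma$ has a continuous density $L$, then $L_r$ is the derivative of the volume of the ball of radius $r$, and we follow Le Gall \cite{LG} in calling it the area of the sphere. For the Brownian plane, he proved that $L$ has a continuous derivative $\dot L$, that the pair $(L,\dot L)$ is Markov, and that
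\begin{equation}\label{LGeq}
\dd \dot L_r=4\sqrt{L_r}\,\dd B_r+b(L_r,\dot L_r)\,\dd r
\end{equation}
for a Brownian motion $B$ and an explicit function $b$. The proof relies on a coupling with super-Brownian motion, which has no known counterpart for other values of $\gamma$. We will show that the noise in \eqref{LGeq} is nevertheless one member of a one-parameter family. Set
$$H:=\frac{d-1}{2}\in\Big(\frac12,2\Big).$$

\begin{theorem}\label{reg}
Almost surely, $\Gamma$ has a density $(L_r)_{r>0}$ which is locally of class $C^\beta$ for every $\beta<H$, and which is not of class $C^\beta$ on any interval for any $\beta>H$. If $d>3$, then $L$ is continuously differentiable. If $d\leq 3$, then $L$ fails to be differentiable at almost every point of the dense open set $\{L>0\}$.
\end{theorem}

Our main result identifies the fluctuations. For $\alpha\in(0,1)$, let $(B^\alpha_u)_{u\in\R}$ be a standard fractional Brownian motion with Hurst index $\alpha$, independent of the cone.

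\begin{theorem}\label{main}
There is a constant $\mathfrak s=\mathfrak s_\gamma\in(0,\infty)$ such that, for every $r>0$, the following convergence holds in distribution as $\ve\to0$, jointly with $L_r$.
\begin{enumerate}
\item[\rm(i)] If $d<3$, then $\big(\ve^{-H}(L_{r+\ve u}-L_r)\big)_{u\in\R}\longrightarrow \big(\mathfrak s\sqrt{L_r}\,B^H_u\big)_{u\in\R}$.
\item[\rm(ii)] If $d>3$, then $\big(\ve^{-(H-1)}(\dot L_{r+\ve u}-\dot L_r)\big)_{u\in\R}\longrightarrow \big(\mathfrak s\sqrt{L_r}\,B^{H-1}_u\big)_{u\in\R}$.
\item[\rm(iii)] If $d=3$, then $\ve^{-1}(L_{r+\ve}-2L_r+L_{r-\ve})\longrightarrow \mathfrak s\sqrt{L_r}\,G$, where $G$ is an independent standard normal variable.
\end{enumerate}
In {\rm(i)} and {\rm(ii)}, the topology is that of uniform convergence on compact sets.
\end{theorem}

When $d=4$, the limit in (ii) is a Brownian motion, as \eqref{LGeq} predicts. No other surface in the family satisfies an equation of this kind.

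\begin{corollary}\label{semi}
Suppose that $d>3$. Then $\dot L$ is a semimartingale if and only if $\gamma=\sqrt{8/3}$.
\end{corollary}

Differentiability thus undergoes a phase transition at the unique $\gamma_*$ such that $d_{\gamma_*}=3$. The bounds of \cite{DG} give $\sqrt3/2\leq\gamma_*\leq\sqrt{3/2}$. In particular, the area is $C^1$ for the surfaces associated with spanning-tree-weighted maps ($\gamma=\sqrt2$) and with the Ising model ($\gamma=\sqrt3$). We do not compute $\mathfrak s_\gamma$, and we leave open whether $(L,\dot L)$ can be Markov when $\gamma\neq\sqrt{8/3}$.

In the Brownian case, these questions go back to work on the density of ISE. Bousquet-M\'elou and Janson \cite{BMJ} conjectured that this density is $C^1$. Chapuy and Marckert \cite{CM} proved it, with the sharp H\"older exponent, and predicted a stochastic differential equation. Such an equation was obtained for super-Brownian local times by Le Gall and Perkins \cite{LGP}, and it underlies \eqref{LGeq}. For general $\gamma$, the closest results are the volume estimates of Ang, Falconet and Sun \cite{AFS} and the computation of the dimension $d-1$ of ball boundaries in \cite{GPS}. The ``distance profile'' whose variation is studied by Bhatia \cite{Bha} is a different process, namely the distance to a point moving along the boundary.

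Let us explain the value of $H$. A shell of width $\ve$ is covered by about $\ve^{1-d}$ balls of volume $\ve^d$. If their contributions were independent, the volume of the shell would fluctuate by $\ve^{(d+1)/2}=\ve^{H+1}$. The difficulty is to show that larger scales do not contribute more. For this, one needs the distance from $0$ to a typical point $z$ to have a law that is smooth to all orders, even given the distances to all points that are not close to $z$. Adding a bump function to the field is a standard way of obtaining a density (see \cite{MQ}, and \cite{Cai} for joint densities). It gives no higher regularity, because a distance is an infimum.

Our main tool is an exact transformation. By the strong confluence theorem of Bhatia and Kavvadias \cite{BK}, geodesics cross an annulus around $z$ through finitely many arcs. We view the lengths of these arcs as tolls. We raise the toll on the arcs that geodesics from $0$ use inwards, and lower it by the same amount on those that they use outwards. This adds a constant to the distance from $0$ inside the annulus, and leaves that distance unchanged outside. Doing so in many annuli at once gives superpolynomial decay of characteristic functions (Proposition \ref{screen}). We then apply Stein's method for locally dependent sums \cite{Ste,Bol}.

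Section \ref{prelim} collects the results that we quote and some estimates near a typical point. The toll argument is developed in Section \ref{sec:toll}. In Section \ref{sec:mom} we use it to construct the density, and in Section \ref{sec:stein} to prove an approximate Gaussian integration by parts formula. The three statements above are derived in Section \ref{sec:fin}.

\section{Preliminaries}\label{prelim}

\subsection{Liouville quantum gravity}

Set $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2$. We write $B_s(z)$ for open Euclidean disks and $\D=B_1(0)$. Let $h^0$ be a whole-plane Gaussian free field (GFF) with average zero on $\partial\D$.

Let $g$ be a GFF plus a continuous function, possibly with finitely many singularities of the form $-\gamma\log|\cdot-z|$. It defines a measure $\mu_g$ and a length metric $D_g$ inducing the Euclidean topology \cite{DS,GM,DFGPS}. For $V$ open, the restriction of $\mu_g$ to $V$ and the internal metric $D_g(\cdot,\cdot;V)$ are determined by $g|_V$. Simultaneously for all continuous $\varphi$, replacing $g$ by $g+\varphi$ multiplies the length element by $e^{\xi\varphi}$ and the area element by $e^{\gamma\varphi}$. The field $g(z+s\,\cdot)+Q\log s$ describes the same surface after the change of coordinates $x\mapsto z+sx$.

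Until the end of Section \ref{sec:fin} we work with
$$h=h^0-\gamma\log|\cdot|,\qquad D=D_h,\qquad \mu=\mu_h,\qquad \fd(x)=D(0,x),$$
and $h_s(z)$ denotes the average of $h$ on $\partial B_s(z)$. Closed $D$-balls are compact, so that geodesics exist. A \emph{standard field} is a field with the law of $h|_\D$. In its circle average embedding, the cone restricted to $\D$ is a standard field. Moreover, the law of the cone as a pointed metric measure space is invariant when distances are multiplied by $t>0$ and volumes by $t^d$ \cite[Section 4]{DMS}.

We will use the following results.
\begin{enumerate}
\item[(P1)] \cite[Theorem 1.9]{DFGPS} If $K_1,K_2$ are disjoint compact connected subsets of a domain $V$, not reduced to points, then $D_{h^0}(K_1,K_2;V)$ has finite moments of all real orders.
\item[(P2)] \cite[Proposition 3.1]{AFS} For every $T>0$, $\mu(\{\fd\leq T\})$ has finite moments of all positive orders. (This is stated for the unit ball, but the normalization of the metric is arbitrary.)
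\item[(P3)] \cite[Theorem 1.2]{GPS} A.s., for every neighborhood $V$ of $0$, there are a neighborhood $V'\subset V$ of $0$ and a point of $V\setminus V'$ that lies on every $D_{h^0}$-geodesic from $V'$ to $\C\setminus V$.
\item[(P4)] \cite[Theorem 2 and Proposition 5]{BK} A.s., whenever $D_{h^0}$-geodesics $P_j$ converge to a geodesic $P$ in the Hausdorff sense, the symmetric difference of $P_j$ and $P$ is eventually contained in any given neighborhood of the endpoints of $P$. Furthermore, every sub-arc of a geodesic that avoids the endpoints is the unique geodesic between its own endpoints.
\item[(P5)] \cite[Lemma 3.1]{GMloc} Fix $0<b_1<b_2<1$ and radii $v_k$ with $v_{k+1}\leq b_1v_k$. Let $E_k$ be an event of probability at least $p$, determined by the restriction of $h^0-h^0_{v_k}(0)$ to $\{b_1v_k<|x|<b_2v_k\}$. For every $p>0$, the probability that none of $E_1,\ldots,E_m$ occurs is exponentially small in $m$. For every $N$, if $p$ is close enough to $1$, the probability that fewer than half of them occur is $O(e^{-Nm})$. The constants depend only on $b_1,b_2,p,N$.
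\end{enumerate}

\subsection{The neighborhood of a typical point}

Fix $a\in(0,1/4)$ and $T>1$, and set $K=\{a\leq|x|\leq 1/2\}$. We will study the truncated profile
$$\nu(A):=\mu(\{x\in K:\fd(x)\in A,\ \fd(x)\leq T\}).$$
By (P2), $\nu(\R)$ has moments of all orders. The radius $r$ will vary in a fixed compact interval $I\subset(-\infty,T)$.

Consider the finite measure $\wh\P(\dd h,\dd z)=\P(\dd h)\one_K(z)\mu(\dd z)$. By Girsanov's theorem, $\wh\P=\int_K\P_z\,|z|^{-\gamma^2}\dd z$, where under $\P_z$ the field $h$ has the law of
$$h^0-\gamma\log|\cdot|-\gamma\log|\cdot-z|+\gamma\log(|\cdot|\vee1).$$
Set $s_0=a/4$. By the Cameron--Martin theorem, under $\P_z$,
\begin{equation}\label{ac}
\begin{array}{c}\text{the law of $h(z+s_0\,\cdot)-h_{s_0}(z)$ on $\D$ has a density with respect to}\\ \text{the law of a standard field, which is bounded in $L^2$ uniformly in $z\in K$.}\end{array}
\end{equation}

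From now on $\ve\to0$ and $n=\log(1/\ve)$. The letter $c$ denotes positive exponents that depend only on $\gamma$. Constants $C$ may depend on any fixed parameter, but not on $\ve$, $z$ or $r$. We write $O(\ve^\infty)$ for a quantity that is $O(\ve^N)$ for every $N$. An event has \emph{overwhelming probability} if its complement has measure $O(\ve^\infty)$. We write $X\prec b$ if, for every $\kappa>0$, the bound $|X|\leq\ve^{-\kappa}b$ holds with overwhelming probability. Since $\mu(K)$ has a finite moment of some order greater than $1$, the variable $\nu(\R)$ also has all moments under $\wh\P$.

The typical size of distances at Euclidean scale $s$ around $z$ is
$$\sigma(s):=s^{\xi Q}e^{\xi h_s(z)}.$$
Under $\P_z$, $\log\sigma(s_0)$ is Gaussian with bounded mean and variance, and $\log\sigma(s_0e^{-t})=\log\sigma(s_0)-qt+\xi W_t$, where $q=\xi(Q-\gamma)>0$ and $W$ is a Brownian motion. Hence, with overwhelming probability,
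\begin{equation}\label{rad1}
|\log\sigma(s_0)|\leq n^{3/4},\qquad \sigma(s_0e^{-t})\leq e^{-qt/2}\quad\text{for all }t\geq n^2.
\end{equation}
Moreover, for $l\geq1$ and $b\geq 2ql$,
\begin{equation}\label{rad2}
\P_z\Big(\sup_{t,t'\leq 2n^2,\ |t-t'|\leq l}\Big|\log\frac{\sigma(s_0e^{-t})}{\sigma(s_0e^{-t'})}\Big|\geq b\Big)\leq Cn^2e^{-cb^2/l}.
\end{equation}

A \emph{level} is a number $\rho\in[\ve^2,\ve^\delta]$, where $\delta>0$ is fixed. Estimates will be uniform in the levels. We set
$$R_\rho:=\inf\{s>0:\sigma(s)\geq\rho\}\wedge s_0,\qquad N_\rho:=B_{R_\rho}(z).$$

\begin{lemma}\label{size}
Let $\rho\leq\rho'$ be levels. Under $\P_z$, we have $D(z,\partial N_\rho)\prec\rho$ and
$$\mu(\{x\in N_\rho:\fd(x)\leq\fd(z)+\rho'\})\prec(\rho')^d.$$
\end{lemma}

\proof Put $v_j=2^{-j}s_0$. Take a loop around $z$ in $B_{v_j}(z)\setminus B_{v_{j+1}}(z)$ and a path joining the circles of radii $v_j$ and $v_{j+2}$. By (P1), scaling and \eqref{ac}, we can choose them so that their total length divided by $\sigma(v_j)$ has all moments bounded uniformly in $j$. Let $j_0$ be the largest $j$ with $v_{j+1}\geq R_\rho$. The union of these curves over $j\geq j_0$ is connected and accumulates at $z$. Since $\sigma<\rho$ on $(0,R_\rho)$, \eqref{rad1} and \eqref{rad2} show that its total length $\Theta$ satisfies $\Theta\prec\rho$. We thus have a loop that separates $N_\rho$ from $0$ and whose points are all within distance $\Theta$ of $z$. This gives the first bound. A geodesic from $0$ to $x\in N_\rho$ meets the loop at some point $y$, so that
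$$D(z,x)\leq\Theta+\fd(x)-\fd(y)\leq2\Theta+\fd(x)-\fd(z).$$

It remains to check that, for any level $\rho$, the $D$-ball of radius $\rho$ around $z$ has volume $\prec\rho^d$. By \eqref{ac} and \eqref{rad1}, we may consider instead the ball around $0$ for a standard field. Fix a small $\kappa>0$ and let $s$ be the largest radius in $(0,1]$ such that $\sigma(s)=\ve^{-\kappa}\rho$. By the strong Markov property of circle averages, $h(s\,\cdot)-h_s(0)$ is again a standard field on $\D$. For this field, distances are divided by $\ve^{-\kappa}\rho$ and volumes by $(\ve^{-\kappa}\rho)^d$. Its ball of radius $\ve^\kappa$ stays in $\D$ with overwhelming probability by (P1), and has volume $\prec1$ by (P2). \endproof

Call an event \emph{local} if it depends only on $z$, on $h|_{B_{s_0}(z)}$ and on independent extra randomness. For $t>0$, set $\omega_t(y)=t^{-1}(1+|y-r|/t)^{-2}$.

\begin{lemma}\label{dens}
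For every local event $E$ and every $t>0$, we have $\wh\E[\omega_t(\fd(z))\one_E]\leq C\,\wh\P(E)^{1/2}$.
\end{lemma}

\proof Let $\varphi\geq0$ be smooth, supported in $\{s_0<|x-z|<3s_0\}$, and equal to $1$ on a smaller concentric annulus. Under $\P_z$, write $h=h^\perp+\zeta\varphi$, where $\zeta$ is Gaussian and independent of $h^\perp$ and $E$. Let $\Theta$ be the $D_{h^\perp}$-distance across the smaller annulus. Every path from $0$ to $z$ crosses this annulus, so $\fd(z)$ is an increasing function of $\zeta$ with derivative at least $\xi e^{\xi\zeta}\Theta$. Given $h^\perp$ and $E$, it therefore has a density bounded by $C/\Theta$. By (P1), $1/\Theta$ is bounded in $L^2$. We conclude with the Cauchy--Schwarz inequality. \endproof

Given $0<a_0<a_1<a_2<1/2$, say that a field $g$ has a \emph{gate} if some point $p$ with $a_1<|p|<a_2$ lies on every geodesic of $D_g(\cdot,\cdot;\{a_0<|x|<1/2\})$ that joins the circles of radii $a_1$ and $a_2$ and stays between them. This depends only on the restriction of $g$ to $\{a_0<|x|<1/2\}$, up to an additive constant. On this event, whatever the field elsewhere, every geodesic from $\{|x|\geq a_2\}$ to $\{|x|\leq a_1\}$ passes through $p$. Since geodesics are injective, a geodesic with both endpoints in $\{|x|\geq a_2\}$ avoids $\{|x|\leq a_1\}$.

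We say that there is a gate \emph{between radii $v$ and $v'$} if $h(z+s\,\cdot)$ has a gate for some $s=a_0^js_0$ such that $v\leq a_0s$ and $s\leq v'$.

\begin{lemma}\label{gate}
We can fix $a_0,a_1,a_2$ so that $h^0$ has a gate with positive probability. Then, for $v<v'\leq s_0$, the $\P_z$-probability that there is no gate between radii $v$ and $v'$ is at most $C(v/v')^c$. For levels $\rho<\rho'$, the probability that there is none between $R_\rho$ and $R_{\rho'}$ is at most $Cn^2(\rho/\rho')^c+O(\ve^\infty)$.
\end{lemma}

\proof By (P3), if $b$ is small, then with high probability some point of $\{b<|x|<1\}$ lies on all geodesics joining the circles of radii $b$ and $1$. Geodesics between points of $\{b\leq|x|\leq1\}$ stay in a bounded set. They also stay away from $0$: otherwise, by (P3) applied to $V=B_b(0)$, one of them would visit the same point twice. So, with high probability, the internal metric of a large enough annulus agrees with $D_{h^0}$ on $\{b\leq |x|\leq 1\}$. The first assertion follows by scaling.

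The second one follows from (P5) and \eqref{ac}, since the logarithmic term is a Cameron--Martin shift on an annulus. By \eqref{rad1} and \eqref{rad2}, outside an event whose probability is as required, we have $R_\rho\geq s_0e^{-n^2}$ and $\log(R_{\rho'}/R_\rho)\geq c\log(\rho'/\rho)$. A union bound over $O(n^2)$ ranges of radii completes the proof. \endproof

\section{The toll argument}\label{sec:toll}

The exponent in Lemma \ref{gate} cannot be made arbitrarily large, so a single gate will not suffice for our main estimate. We replace it by a structure that is present almost surely in an annulus of fixed shape. Set
$$\U=\{1/8<|x|<7/8\},\qquad \A=\{2/8\leq|x|\leq6/8\},\qquad\M=\{3/8\leq|x|\leq5/8\}.$$
For a field $g$ on $\U$, a \emph{passage} is a geodesic of $D_g(\cdot,\cdot;\U)$ that is contained in $\A$ and has both endpoints on $\partial\A$. Its \emph{flux} is $+1$ if it goes from the outer circle to the inner circle, $-1$ in the opposite case, and $0$ otherwise. We fix a countable family of smooth functions $\varphi:\U\to[0,1]$ such that, for each $x\in\U$, the family contains functions that equal $1$ near $x$ and have arbitrarily small support.

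A \emph{toll system} for $g$ consists of a finite set $\ee$ and, for each $e\in\ee$, of
\begin{itemize}
\item an open set $V_e\subset\M$, these sets being pairwise disjoint, and two points $p_e,q_e\in V_e$;
\item a function $\varphi_e$ of our family with support in $V_e\setminus\{p_e,q_e\}$;
\item a compact interval $I_e$ of length at most $1$.
\end{itemize}
We require the following two properties.
\begin{enumerate}
\item[(T1)] The \emph{toll} $\ell_e(t_e):=D_{g+t_e\varphi_e}(p_e,q_e;V_e)$ is increasing on $I_e$, with slopes bounded away from $0$.
\item[(T2)] Let $t\in\prod_eI_e$, and let $P$ be a passage of $g+\sum_et_e\varphi_e$. For each $e$, either $P$ avoids $\mathrm{supp}\,\varphi_e$, or $P$ has a sub-arc in $V_e$ with endpoints $p_e,q_e$, outside of which it avoids $\mathrm{supp}\,\varphi_e$. Set $n_e(P)=0$ in the first case. In the second case, set $n_e(P)=+1$ if $P$ visits $p_e$ before $q_e$, and $n_e(P)=-1$ otherwise. Then $\sum_en_e(P)$ is the flux of $P$.
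\end{enumerate}

\begin{lemma}\label{tollsys}
Suppose that the law of $g$ is absolutely continuous with respect to that of $h^0|_\U$. Then a.s.\ $g$ has a toll system in which each $I_e$ is a neighborhood of $0$.
\end{lemma}

\proof We may take $g=h^0|_\U$. Sub-arcs of passages that are shorter than $D_g(\A,\partial\U)$ are geodesics of the whole plane. Covering a passage by finitely many of them, we get from (P4):
\begin{enumerate}
\item[(a)] if passages $P_j$ converge uniformly to $P$, then $P_j\cap\M\subset P$ for large $j$;
\item[(b)] a short sub-arc of a passage near a point of $\M$ is the unique geodesic between its endpoints.
\end{enumerate}
Passages, parametrized at constant speed, form a compact set by the Arzel\`a--Ascoli theorem. By (a), there is therefore a finite union $\nn$ of passages such that $P\cap\M\subset\nn$ for every passage $P$. By (b), two passages through $x\in\M$ that share another point close to $x$ coincide between these two points. So, near each point of $\nn\cap\M$, the set $\nn$ is a finite union of arcs that meet only at this point.

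We can thus find a finite set $F\subset\nn$ with the following property. Each component of $\nn\setminus F$ that meets $\{7/16\leq|x|\leq9/16\}$ is an open arc, relatively open in $\nn$, whose closure is an arc in the interior of $\M$. A passage that meets such an arc runs through all of it. Choose a circle centered at $0$, with radius in $(7/16,9/16)$, that avoids $F$. Let $\ee$ be the finite set of those arcs that have one endpoint on each side of the circle, and orient them inwards. Recording the side of the circle at the successive visits of a passage to $F$, we see that its flux is its signed number of traversals of arcs of $\ee$.

In each $e\in\ee$, choose a point $x_e$ and a short closed sub-arc $[p_e,q_e]$, oriented like $e$, that has $x_e$ in its interior and is the unique geodesic between its endpoints. Let $V_e\subset\M$ be disjoint open neighborhoods of these sub-arcs. Choose $\varphi_e$ equal to $1$ near $x_e$, with a support in $V_e$ that meets $\nn$ only in the interior of $[p_e,q_e]$. Then (T2) holds for $t=0$.

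Suppose that (T2) fails for a sequence $t^j\to0$ and passages $P_j$ of $g+\sum t^j_e\varphi_e$. The corresponding metrics differ from $D_g$ by factors tending to $1$. Along a subsequence, $P_j$ thus converges uniformly to a passage $P$ of $g$, which has the same flux as $P_j$ for large $j$. If $P$ avoids $\mathrm{supp}\,\varphi_e$, then so does $P_j$ for large $j$. Otherwise $P$ contains $[p_e,q_e]$. Consider a short time window around the visit of $P$ to $p_e$. During this window $P_j$ stays away from all the supports, so that it is a geodesic for $D_g$. By (P4), it visits $p_e$ during the window when $j$ is large. The same holds for $q_e$. By uniform convergence, the sub-arc of $P_j$ between these two visits lies in $V_e$ and meets $\{\varphi_e=1\}$, and the rest of $P_j$ avoids $\mathrm{supp}\,\varphi_e$. So $n_e(P_j)=n_e(P)$ for all $e$, which is a contradiction. Hence (T2) holds for small $t$.

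Finally, as $t_e\to0$, the geodesics from $p_e$ to $q_e$ for $g+t_e\varphi_e$ converge to $[p_e,q_e]$, by uniqueness. For small $t_e$ they lie in $V_e$ and have length at least some $b>0$ in $\{\varphi_e=1\}$. This gives $\ell_e(t_e)\leq\ell_e(t'_e)-b(1-e^{-\xi(t'_e-t_e)})$ for small $t_e<t_e'$, which is (T1). \endproof

We now describe the conditional law of the tolls. A \emph{template} $\tau$ is a finite collection of functions $\varphi_e$ of our family with disjoint supports in $\M$, together with intervals $I_e$ with rational endpoints. Given $\tau$, write
$$g=g^\tau+\sum_et_e\varphi_e,\qquad t_e=(g,\varphi_e)_\nabla/(\varphi_e,\varphi_e)_\nabla,$$
where $(\cdot,\cdot)_\nabla$ is the Dirichlet inner product. Say that $\tau$ \emph{fits} $g$ if $t\in\prod I_e$ and $\tau$ can be completed into a toll system for $g^\tau$. By Lemma \ref{tollsys}, a.s.\ some template fits $g$. Let $\tau=\tau(g)$ be the first one in a fixed enumeration, and call $(\tau,g^\tau)$ the \emph{skeleton} of $g$. By measurable selection, we choose $V_e,p_e,q_e$ as functions of the skeleton (each $V_e$ can be taken to be a finite union of rational disks).

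Suppose that $g$ is a GFF plus a deterministic harmonic function on $\U$. For a fixed template, the $t_e$ are then independent centered Gaussian variables, independent of $g^\tau$. Given the skeleton, the density of $t$ is therefore proportional to the Gaussian density times the indicator function of $\{t:\tau(g^\tau+\sum t_e\varphi_e)=\tau\}$. By (T1), the vector $(\ell_e(t_e))_{e\in\ee}$ also has a conditional density, which we denote by $f_g$. Say that $g$ is \emph{$(\eta,\Lambda)$-good} if $|\ee|\leq\Lambda$, if $\ell_e\geq1/\Lambda$ on $I_e$ for every $e$, and if
\begin{equation}\label{good}
2^{|\ee|}\,\|f_g-f_g(\cdot+v)\|_{L^1}\leq\eta\qquad\text{whenever }|v|_\infty\leq1/\Lambda.
\end{equation}
This is a property of the skeleton. For fixed $\eta>0$, its probability tends to $1$ as $\Lambda\to\infty$, because translations are continuous in $L^1$.

The \emph{inner data} at level $\rho$ consist of $(\sigma(s))_{s\leq R_\rho}$ and of the restrictions of $\mu$ and $\fd-\fd(z)$ to $N_\rho$. The \emph{outer data} at level $\rho$ consist of $R_\rho$ and of the restrictions of $\mu$ and $\fd$ to $\C\setminus N_\rho$.

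\begin{proposition}\label{screen}
Fix $\delta>0$, and let $\rho,\rho'$ be levels with $\rho\leq\ve^\delta\rho'$. Let $Y$ be a function of the inner data at level $\rho$ and the outer data at level $\rho'$, with $|Y|\leq1$. Then, uniformly in $Y$ and in $|\lambda|\geq1/\rho$,
$$\E_z[e^{\II\lambda\fd(z)}\,Y]=O(\ve^\infty).$$
\end{proposition}

\proof Fix $N$. We will prove the bound $O(\ve^N)$.

\smallskip\noindent\emph{Step 1: choice of the annuli.} Let $s_k=8^{-k}s_0$, and let $g_k$ be the restriction of $h(z+s_k\,\cdot)-h_{s_k}(z)$ to $\U$. The annuli $z+s_k\U$ are disjoint, and lengths in the $k$-th one are $\sigma(s_k)$ times the lengths for $g_k$. Let $k_*$ be the largest $k$ with $\sigma(s_k)\geq\sqrt{\rho\rho'}$. Put $m=\lfloor\alpha n\rfloor$, and let $J$ be the set of all $k\in\{k_*+1,\ldots,k_*+m\}$ such that $g_k$ is $(\eta,\Lambda)$-good.

The constants are chosen in the following order. By \eqref{rad1} and \eqref{rad2}, we can take $\alpha$ so small that, outside an event of probability $O(\ve^N)$, we have $k_*\leq n^2$ and
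\begin{equation}\label{window}
\sigma(s_k)\geq\ve^{-\delta/4}\rho\quad\text{for }k_*<k\leq k_*+m+1,\qquad\sigma(s)<e^{-\xi}\rho'\quad\text{for }s\leq s_{k_*+1}.
\end{equation}
Next we take $\eta=e^{-3N/\alpha}$, so that $\eta^{m/2}=O(\ve^N)$. Finally, by (P5), \eqref{ac} and a union bound over $k_*$, we can take $\Lambda$ so large that $|J|\geq m/2$ outside an event of probability $O(\ve^N)$.

We condition on $k_*$, on the templates $\tau(g_k)$ for $k_*<k\leq k_*+m$, and on the field obtained by setting the corresponding coordinates $t_e$ to $0$. This determines $J$, and we also condition on the coordinates in the annuli with $k\notin J$. The functions $\varphi_e$ do not affect the numbers $\sigma(s_k)$, hence do not affect $k_*$. The template of $g_k$ depends on $g_k$ only. So the remaining coordinates are conditionally independent for different $k\in J$, with the laws described before the proposition. Let $\ee_k$ be the index set for $g_k$. From now on, $\ell_e$ denotes the toll of $e\in\ee_k$ multiplied by $\sigma(s_k)$, and $f_k$ denotes the conditional density of $(\ell_e)_{e\in\ee_k}$.

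Moving the coordinates inside the intervals $I_e$ changes $\sigma(s)$ by a factor at most $e^\xi$. We may therefore assume that the conditioning is such that $|J|\geq m/2$ and that \eqref{window} holds for some value of the coordinates. Then $R_\rho$ and $R_{\rho'}$ do not depend on the coordinates, the annuli of $J$ lie in $N_{\rho'}\setminus N_\rho$, and all tolls are at least $\ve^{-\delta/4}\rho/\Lambda$.

\smallskip\noindent\emph{Step 2: shifting the tolls.} Put $w=\ve^{-\delta/8}\rho$, and fix for each $k\in J$ a cube $C_k\subset\R^{\ee_k}$ of side $w$. Call a value $t$ of the coordinates \emph{admissible} if $t_e\in I_e$ for all $e$ and the $k$-th toll vector lies in $C_k$ for all $k\in J$. Write $\fd_t$ for the distance from $0$ in the corresponding metric.

Let $P$ be a geodesic for $t$, from $0$ to a point $x$ of $N_\rho$ or of $\C\setminus N_{\rho'}$. Its excursions in $z+s_k\A$ are passages, after rescaling. Since $P$ is injective, it traverses each toll at most once, and (T2) gives
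\begin{equation}\label{flux}
\sum_{e\in\ee_k}n_e(P)=\one_{N_\rho}(x)\qquad\text{for every }k\in J.
\end{equation}
The sub-arc of $P$ between $p_e$ and $q_e$ has length $\ell_e(t_e)$, and outside these sub-arcs $P$ avoids all the supports. Let $t'$ be another admissible value, and replace each of these sub-arcs by a path in $V_e$ that is nearly optimal for $t'$. We get
\begin{equation}\label{repl}
\fd_{t'}(y)\leq\fd_t(y)+\sum_{e\text{ traversed by $P$ before }y}(\ell_e(t'_e)-\ell_e(t_e))
\end{equation}
for every $y\in P$ that is not interior to one of the sub-arcs. The sum is at most $m\Lambda w$.

We claim that all such geodesics, for all admissible values, traverse a given toll in the same direction. Suppose on the contrary that a geodesic for $t$ goes from $p_e$ to $q_e$, and that a geodesic for $t'$ goes from $q_e$ to $p_e$. Then $\fd_t(q_e)-\fd_t(p_e)=\ell_e(t_e)$ and $\fd_{t'}(p_e)-\fd_{t'}(q_e)=\ell_e(t'_e)$. Applying \eqref{repl} to each of the two geodesics gives
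$$\ell_e(t_e)+\ell_e(t'_e)=\big(\fd_{t'}(p_e)-\fd_t(p_e)\big)+\big(\fd_t(q_e)-\fd_{t'}(q_e)\big)\leq2m\Lambda w.$$
For small $\ve$, this contradicts the lower bound on the tolls.

So there are vectors $\varsigma^k\in\{-1,1\}^{\ee_k}$, depending on the conditioning and on the cubes, such that $n_e(P)\in\{0,\varsigma^k_e\}$ for all $P$ as above. Suppose that $t,t'$ are admissible and that, for each $k$, the $k$-th toll vector of $t'$ is that of $t$ plus $\Delta_k\varsigma^k$, with $\Delta_k\in\R$. By \eqref{flux}, the sum in \eqref{repl} for $y=x$ equals $\one_{N_\rho}(x)\sum_k\Delta_k$. Exchanging $t$ and $t'$, we obtain the exact identities
$$\fd_{t'}=\fd_t+\sum_{k\in J}\Delta_k\quad\text{on }N_\rho,\qquad\qquad\fd_{t'}=\fd_t\quad\text{on }\C\setminus N_{\rho'}.$$
The measure $\mu$ is unchanged on both sets. Hence $Y$ takes the same value for $t$ and $t'$, whereas $\fd(z)$ is shifted by $\sum_k\Delta_k$.

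\smallskip\noindent\emph{Step 3: the characteristic function.} For $F\in L^1(\R)$, we have $2|\int e^{\II\lambda y}F(y)\dd y|\leq\|F-F(\cdot+\pi/\lambda)\|_{L^1}$. We integrate first along the lines with directions $\varsigma^k$. By Step 2, the contribution of the cubes $(C_k)_{k\in J}$ to the conditional expectation of $e^{\II\lambda\fd(z)}Y$ has modulus at most
$$\prod_{k\in J}\frac12\big\|f_k\one_{C_k}-(f_k\one_{C_k})(\cdot+\pi\varsigma^k/\lambda)\big\|_{L^1}.$$
Partition each $\R^{\ee_k}$ into cubes of side $w$, using independent grids with uniformly distributed origins. We sum over the cubes, and bound each factor by its sum over all sign vectors. For $v=\pi\varsigma/\lambda$ with $\varsigma\in\{-1,1\}^{\ee_k}$,
$$\sum_C\|f_k\one_C-(f_k\one_C)(\cdot+v)\|_{L^1}\leq\|f_k-f_k(\cdot+v)\|_{L^1}+2\int f_k(y)\,\one_{\{y,\ y+v\text{ in different cubes}\}}\,\dd y.$$
The average of the last integral over the grid is at most $\Lambda|v|_\infty/w\leq\pi\Lambda\ve^{\delta/8}$. Moreover $|v|_\infty/\sigma(s_k)\leq\pi\ve^{\delta/4}\leq1/\Lambda$, so that \eqref{good} applies. The conditional expectation is thus bounded by
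$$\big(\eta/2+2^\Lambda\pi\Lambda\,\ve^{\delta/8}\big)^{|J|}\leq\eta^{m/2}=O(\ve^N).\qquad\qedhere$$
\endproof

\section{A density for the profile of distances}\label{sec:mom}

Let $\mathcal S_0$ be the space of real Schwartz functions whose Fourier transform has compact support in $\R\setminus\{0\}$. For $\psi\in\mathcal S_0$ and $r\in I$, set
$$\psi_\ve(y)=\psi\Big(\frac{y-r}{\ve}\Big),\qquad X=\int\psi_\ve\,\dd\nu.$$
Let $\delta>0$, and let $Y$ be a function of the outer data at a level $\rho\geq\ve^{1-\delta}$, bounded by a fixed power of $1/\ve$. Fourier inversion and Proposition \ref{screen}, applied with the levels $\ve^{1-\delta/2}$ and $\rho$, give
\begin{equation}\label{vanish}
\wh\E[\psi_\ve(\fd(z))\,Y]=O(\ve^\infty).
\end{equation}

We also fix an even Schwartz function $\chi$ whose Fourier transform is real, equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. We set $\chi_t=t^{-1}\chi(\cdot/t)$ and $\Delta_t=(\chi_t-\chi_{2t})*\nu$. The $j$-th derivative $\Delta_\ve^{(j)}(r)$ is of the form $\ve^{-j-1}X$ for some $\psi\in\mathcal S_0$. We write $\|\cdot\|_p$ for the norm in $L^p(\P)$.

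\begin{proposition}\label{mom}
For $\psi\in\mathcal S_0$, $p\geq1$ and $\kappa>0$, we have $\|X\|_p\leq C\ve^{(d+1)/2-\kappa}$. The measure $\nu$ has a density $L$ on $(-\infty,T)$, which is a.s.\ locally of class $C^\beta$ for every $\beta<H$. Furthermore, $\chi_t*\nu(r)\to L_r$ in every $L^p$ as $t\to0$, uniformly in $r\in I$, and $\sup_{r\in I}\|L_r\|_p<\infty$.
\end{proposition}

\proof Let $p$ be an integer, $\rho=\ve^{1-\delta}$ and $b=\ve^{-\delta}\rho^d$, with $\delta$ small. Set $f(x)=\mathrm{sgn}(x)(|x|\wedge\ve^{-1})^{2p-1}$ and $\ov X=|X|\wedge\ve^{-1}$. Let $X^\rho$ be the contribution of the points of $N_\rho$ to $X$. Then $X-X^\rho$ is a function of the outer data at level $\rho$. By the definition of $\wh\P$, the rapid decay of $\psi$, and \eqref{vanish},
$$\E[\ov X^{2p}]\leq\E[Xf(X)]=\wh\E\big[\psi_\ve(\fd(z))\,\big(f(X)-f(X-X^\rho)\big)\big]+O(\ve^\infty).$$
Up to an error $O(\ve^\infty)$, we may restrict the last expectation to $\{|\fd(z)-r|\leq\rho\}$. On this event, $|X^\rho|\leq b$ with overwhelming probability. Indeed, the points $x\in N_\rho$ with $|\fd(x)-r|\leq\rho$ are controlled by Lemma \ref{size}, and the others contribute $O(\ve^\infty)\nu(\R)$. It follows that
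$$\E[\ov X^{2p}]\leq Cb\,\E\big[\nu([r-\rho,r+\rho])\,(\ov X+b)^{2p-2}\big]+O(\ve^\infty).$$
Since $\nu(\R)$ has all moments, $\|X\|_{2p}=\|\ov X\|_{2p}+O(\ve^\infty)$. H\"older's inequality then gives
\begin{equation}\label{boot}
\|X\|_{2p}^2\leq Cb\,\|\nu([r-\rho,r+\rho])\|_p+Cb^2.
\end{equation}

We use this bound twice. First, bounding the norm on the right by $\|\nu(\R)\|_p$, we get $\|\Delta_t(r)\|_p\leq Ct^{d/2-1-\kappa}$. Since $d>2$, this is summable over dyadic $t$. So $\chi_{2^{-j}}*\nu(r)$ converges in $L^p$, uniformly on compact subsets of $(-\infty,T)$. The limit is a density of $\nu$, with locally bounded moments. Consequently $\|\nu([r-\rho,r+\rho])\|_p\leq C\rho$, and \eqref{boot} now yields the stated bound on $X$.

In particular, $\|\Delta_t^{(j)}(r)\|_p\leq Ct^{H-j-\kappa}$ for every $j$. We apply the inequality $\sup_I|F|^p\leq C\int_I(|F|^p+|F|^{p-1}|F'|)$ with $p$ large, and then the Borel--Cantelli lemma. This shows that a.s., for every $\beta<H$ and $j\leq2$, $\sup_I|\Delta_t^{(j)}|=O(t^{\beta-j})$ along dyadic $t$. By the Littlewood--Paley characterization of H\"older spaces, the density is of class $C^\beta$. The convergence along non-dyadic $t$ follows from the identity $L-\chi_t*\nu=\sum_{j\geq1}\Delta_{2^{-j}t}$. \endproof

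\section{An integration by parts formula}\label{sec:stein}

We introduce the levels $\rho_j=\ve^{1-j/50}$, $0\leq j\leq8$. For $\psi\in\mathcal S_0$ and $r\in I$, set
$$Z=\ve^{-(d+1)/2}X,\qquad\ov L=\chi_{\rho_6}*\nu(r).$$
By Proposition \ref{mom}, $Z\prec1$ and $\ov L\to L_r$ in every $L^p$. For $f:\R^2\to\C$, let $\|f\|$ be the largest of the uniform norms of $f$ and of its derivatives of orders $1$ and $2$.

\begin{proposition}\label{stein}
There is a constant $v_*\in[0,\infty)$, depending only on $\gamma$, such that for every $\psi\in\mathcal S_0$ and every $f$,
$$\big|\E[Zf(Z,\ov L)]-v(\psi)\,\E[\ov L\,\partial_1f(Z,\ov L)]\big|\leq C\ve^c\|f\|,\qquad v(\psi):=v_*\int_\R|\wh\psi(\lambda)|^2\,|\lambda|^{-d}\,\dd\lambda.$$
\end{proposition}

We first prove a version in which $v(\psi)$ is replaced by an approximation. Let $M$ be a large constant depending on $\gamma$, to be fixed below. Given $A\geq2$, set $\rho=A\ve$ and $\rho^+=A^M\rho$. For a function $\beta$ on $N_\rho$, consider the restriction of $\ve^{-d}\mu$ to $\{x\in N_\rho:|\beta(x)|\leq\rho\}$. Let $\Pi[\beta]$ be its image under $\beta/\ve$ if its mass is at most $A^{d+1}$, and let $\Pi[\beta]=0$ otherwise. We define
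$$\pi'=\Pi[\fd-\fd(z)],\qquad\pi=\Pi[D(\cdot,\partial N_{\rho^+})-D(z,\partial N_{\rho^+})].$$
If there is a gate between $R_\rho$ and $R_{\rho^+}$, with gate point $p$, both functions equal $D(p,\cdot)-D(p,z)$ on $N_\rho$, so that $\pi=\pi'$.

The measure $\pi$ also makes sense for a standard field plus a constant, with $z=0$ and $s_0=1$. If the constant is such that $\sigma(1)\geq\rho^+$, the law of $\pi$ depends only on $A$. To see this, apply the strong Markov property at the largest radius where $\sigma=\rho^+$, as in the proof of Lemma \ref{size}. We let $m_A$ be the expectation of $\pi$ in this setting. It is a finite measure on $\R$ that does not depend on $\ve$, $K$ or $T$. Finally, put $\theta(x)=\int\psi(y)\psi(y+x)\,\dd y$.

\begin{lemma}\label{stein0}
There are $M$ and $\delta>0$, depending only on $\gamma$, such that for $A\in[\ve^{-\delta},\ve^{-2\delta}]$,
$$\big|\E[Zf(Z,\ov L)]-m_A(\theta)\,\E[\ov L\,\partial_1f(Z,\ov L)]\big|\leq CA^{-1}\|f\|.$$
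\end{lemma}

\proof Assume that $\|f\|\leq1$. We write $\approx$ for equality up to $O(A^{-1}+A^{C_0}\ve^c)$, where $C_0$ depends only on $\gamma$. At the end we choose $\delta$ so small that this error is $O(A^{-1})$ and that $\rho^+\leq\rho_1$.

All the variables below are bounded by powers of $\ve^{-1}(1+\nu(\R))$, so events of overwhelming probability may be assumed to hold. By rapid decay, we may also assume that $|\fd(z)-r|\leq\rho$ in presence of the factor $\psi_\ve(\fd(z))$, and that $|\fd(z)-r|\leq\rho_7$ in presence of the factor $\chi_{\rho_6}(\fd(z)-r)$. A superscript $\rho$ or $\rho_7$ indicates the contribution of $N_\rho$ or $N_{\rho_7}$. By Lemma \ref{size} and since $d>2$,
\begin{align}
Z^\rho\prec A^d\ve^{(d-1)/2},\quad\ov L^\rho\prec\rho_6^{d-1}\qquad&\text{if }|\fd(z)-r|\leq\rho,\label{in1}\\
Z^{\rho_7}\prec\ve^{1/5},\quad\ov L^{\rho_7}\prec\ve^{1/5}\qquad&\text{if }|\fd(z)-r|\leq\rho_7.\label{in2}
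\end{align}

Set $u_j=\rho_j^{1/q}$. Let $\mathcal T$ be the event that $s^{q(1+1/200)}\leq\sigma(s)\leq s^{q(1-1/200)}$ for all $s\leq u_8$. It is local, and $\P_z(\mathcal T^c)\leq C\ve^c$. On $\mathcal T$, we have $u_{j-1}<R_{\rho_j}<u_{j+1}$ for $1\leq j\leq7$.

\smallskip\noindent\emph{Step 1: Taylor expansion.} By \eqref{vanish},
$$\E[Zf(Z,\ov L)]\approx\ve^{-(d+1)/2}\,\wh\E\big[\psi_\ve(\fd(z))\big(f(Z,\ov L)-f(Z-Z^\rho,\ov L-\ov L^\rho)\big)\big].$$
The difference equals $Z^\rho\partial_1f(Z,\ov L)+O((Z^\rho)^2+|\ov L^\rho|)$, and $\ve^{-(d+1)/2}|\psi_\ve|\leq C\ve^{-(d-1)/2}\omega_\ve$. By \eqref{in1} and Lemma \ref{dens}, the remainder can be discarded. By \eqref{in2}, we can then replace $\partial_1f(Z,\ov L)$ by
$$F:=\partial_1f(Z-Z^{\rho_7},\ov L-\ov L^{\rho_7}),$$
which is a function of the outer data at level $\rho_7$.

Lemma \ref{size} shows that the truncation at mass $A^{d+1}$ in $\pi'$ is inactive with overwhelming probability. Points $x$ with $|\fd(x)-\fd(z)|>\rho$ contribute $O(\ve^\infty)\nu(\R)$ to $\psi_\ve(\fd(z))Z^\rho$. The local event $\{N_\rho\not\subset K\}$ has $\wh\P$-measure at most $C\ve^c$, so it is negligible by Lemma \ref{dens}. We arrive at
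$$\E[Zf(Z,\ov L)]\approx\wh\E[F\,G(\fd(z))],\qquad G(y):=\frac1\ve\,\psi\Big(\frac{y-r}\ve\Big)\int\psi\Big(\frac{y-r}\ve+x\Big)\,\pi'(\dd x).$$

\smallskip\noindent\emph{Step 2: smoothing.} The random function $G$ is determined by the inner data at level $\rho_6$. The Fourier transform of $G-G*\chi_{\rho_6}$ is bounded by $CA^{d+1}$ and supported in $\{1/\rho_6\leq|\lambda|\leq C/\ve\}$. By Proposition \ref{screen} with the levels $\rho_6$ and $\rho_7$, we may replace $G$ by $G*\chi_{\rho_6}$. Since $\int G=\pi'(\theta)$ and $|G|\leq CA^{d+1}\ve^{-1}|\psi_\ve|$,
$$|G*\chi_{\rho_6}(y)-\pi'(\theta)\chi_{\rho_6}(y-r)|\leq CA^{d+1}\frac{\ve}{\rho_6}\,\omega_{\rho_6}(y).$$
By Lemmas \ref{dens} and \ref{gate}, replacing $\pi'$ by $\pi$ costs at most $CA^{d+1}nA^{-cM}+O(\ve^\infty)$. We fix $M$ so that this is $O(A^{-1})$. Thus
$$\E[Zf(Z,\ov L)]\approx\wh\E[Y\,\pi(\theta)],\qquad Y:=F\,\chi_{\rho_6}(\fd(z)-r).$$

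\smallskip\noindent\emph{Step 3: decoupling.} Under $\P_z$, let $\mathcal A$ be the $\sigma$-field generated by $h$ outside $B_{u_3}(z)$. Let $\tilde h$ be a conditionally independent copy of $h$ given $\mathcal A$, and use tildes for the quantities defined from $\tilde h$. Let $E$ be the event that $\mathcal T$ holds for both fields and that there is a gate between $u_3$ and $u_4$. It is local, and $\P_z(E^c)\leq C\ve^c$.

On $E$, geodesics from $0$ to points outside $B_{u_4}(z)$ avoid the closure of $B_{u_3}(z)$, for both fields. Moreover $R_{\rho_7}=\tilde R_{\rho_7}>u_4$. So the outer data at level $\rho_7$ agree, and $F=\tilde F$. For the gate point $p$ we similarly have $\fd(p)=\tilde\fd(p)$. Also $\fd(z)-\fd(p)=D(p,z)\leq D(z,\partial N_{\rho_5})\prec\rho_5$, and likewise for $\tilde h$. Therefore $Y-\tilde Y\prec(\rho_5/\rho_6)\,\omega_{\rho_6}(\fd(z))$ on $E$. On $E^c$ we apply Lemma \ref{dens} to each of the two fields. This gives
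$$\wh\E[Y\,\pi(\theta)]\approx\wh\E[\tilde Y\,\pi(\theta)]=\wh\E\big[Y\,\E_z[\pi(\theta)\mid\mathcal A]\big].$$

By the Markov property of the GFF, $h(z+u_3\,\cdot)-h_{u_3}(z)$ is on $\D$ the sum of $-\gamma\log|\cdot|$, of a zero-boundary GFF independent of $\mathcal A$, and of an $\mathcal A$-measurable harmonic function $\mathfrak h$. We have $\mathfrak h(0)=0$, and $\sup_{B_{1/2}(0)}|\mathfrak h|\prec1$ by Gaussian tail bounds. A standard field has a decomposition of the same form. Put $v=u_2/u_3$, which is a positive power of $\ve$. The function $\mathfrak h$, smoothly cut off between the radii $v$ and $2v$, has Dirichlet norm $\prec v$. By the Cameron--Martin theorem, the conditional law of our field on $B_v(0)$ is thus within total variation distance $\prec v$ of the law of a standard field on $B_v(0)$.

Suppose that $\sigma(u_3)\geq\rho_3\ve^{1/200}$, as is the case on $\mathcal T$. For a standard field plus the constant $\xi^{-1}\log\sigma(u_3)$, the event $\{R_{\rho^+}<v\}$ then has probability at least $1-C\ve^c$, because $\rho^+\leq\rho_1$. This event, and the measure $\pi$ on it, are determined by the field on $B_v(0)$. It follows that
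$$|\E_z[\pi(\theta)\mid\mathcal A]-m_A(\theta)|\leq CA^{d+1}\ve^c$$
outside a local event of probability at most $C\ve^c$. By Lemma \ref{dens}, $\wh\E[Y\pi(\theta)]\approx m_A(\theta)\,\wh\E[Y]$.

Finally, \eqref{in2} allows us to replace $F$ by $\partial_1f(Z,\ov L)$ in $Y$, and
$$\wh\E[\partial_1f(Z,\ov L)\,\chi_{\rho_6}(\fd(z)-r)]=\E[\ov L\,\partial_1f(Z,\ov L)]+O(\ve^\infty).\qquad\qedhere$$
\endproof

\proof[Proof of Proposition \ref{stein}] Apply Lemma \ref{stein0} to a smooth function $f(x,y)$ that equals $x$ for $|x|\leq\ve^{-\delta/4}$ and satisfies $\|f\|\leq C\ve^{-\delta/4}$. By Proposition \ref{mom},
\begin{equation}\label{var0}
\E[Z^2]=m_A(\theta)\,\E[\ov L]+O(\ve^{3\delta/4}),\qquad A\in[\ve^{-\delta},\ve^{-2\delta}].
\end{equation}
We can choose $T$ and $r$ so that $\E[L_r]>0$. Neither $\E[Z^2]$ nor $\E[\ov L]$ depends on $A$, so $|m_A(\theta)-m_{A'}(\theta)|\leq CA^{-3/4}$ for $A'\in[A,A^2]$. Hence $m_A(\theta)$ converges to a limit $v(\psi)$, with an error $O(A^{-3/4})$. This gives the bound of the proposition, and also
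\begin{equation}\label{var}
\E[Z^2]=v(\psi)\,\E[\ov L]+O(\ve^c).
\end{equation}

It remains to identify $v(\psi)$. Since $\wh\theta=|\wh\psi|^2$, we have $m_A(\theta)=\int_0^\infty|\wh\psi|^2\,\varpi_A\,\dd\lambda$, where $\varpi_A$ is a constant multiple of $\mathrm{Re}\,\wh m_A$. Every real function in $C_c^\infty((0,\infty))$ is a difference of two squares of such functions. So $\varpi_A$ converges to a distribution $\varpi$ on $(0,\infty)$, and $v(\psi)=\langle\varpi,|\wh\psi|^2\rangle$. Replacing $\psi$ by $\psi(\cdot/t)$ amounts to replacing $\ve$ by $t\ve$, so \eqref{var} gives $v(\psi(\cdot/t))=t^{d+1}v(\psi)$. This means that $\varpi$ is homogeneous of degree $-d$, hence a multiple of $\lambda^{-d}$. The multiple is nonnegative by \eqref{var}. \endproof

\section{The fluctuations of areas of spheres}\label{sec:fin}

We first check that the limiting variance does not vanish. Since the error in \eqref{var} is polynomial, a rough lower bound is enough.

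\begin{proposition}\label{pos}
We have $v_*>0$.
\end{proposition}

\proof Take $\psi\in\mathcal S_0$ with $\psi(0)=1$. By \eqref{var}, it suffices to prove that, for every small $\kappa>0$ and a suitable $T$,
\begin{equation}\label{lower}
\liminf_{\ve\to0}\ \ve^{-d(1+3\kappa)-1}\int_{-1}^{T-1}\E[X^2]\,\dd r>0.
\end{equation}
Define $u$ by $u^q=\ve^{1+2\kappa}$, and consider the points $y\in2u\mathbb Z^2$ such that $B_u(y)\subset K$. Call $S_y=B_{u/2}(y)$ the \emph{cell} of $y$ and $B_{a_0u}(y)$ its \emph{core}. Let $g_y=h(y+u\,\cdot)-h_u(y)$ on $\D$, and say that the cell is \emph{gated} if $g_y$ has a gate.

Condition on the field outside the cores of the gated cells. The fields in these cores are then independent. A geodesic from $0$ to a point outside a gated cell avoids its core. So $X$ is the sum of a term determined by the conditioning and of the contributions $X_y$ of the gated cells, where $X_y$ depends only on the conditioning and on the field in the core of $y$. Let tildes refer to the field resampled in the core of $y$. Computing the conditional variance, we get
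$$\E[X^2]\geq\frac12\sum_y\E\big[\one_{\{y\text{ gated}\}}(X_y-\tilde X_y)^2\big].$$

Let $E_y$ be the event that the cell is gated, that $B_{1/2}(0)$ has internal diameter in $\D$ at most $b$ for both $g_y$ and $\tilde g_y$, and that
$$\mu_{g_y}(B_{1/2}(0))\geq1/b,\qquad\mu_{\tilde g_y}(B_{1/2}(0))\leq\tfrac12\,\mu_{g_y}(B_{1/2}(0)).$$
For $b$ large, this event has positive probability when $g_y$ is replaced by $h^0|_\D$. This follows from Lemma \ref{gate} and the Cameron--Martin theorem, since adding a large bump in the core increases the volume as much as we wish. The field $g_y$ differs from a copy of $h^0|_\D$ by a deterministic harmonic function of size $O(u)$. So $\P(E_y)$ is bounded away from $0$.

The covariance of $h^0$ on $\D$ is $-\log|x-x'|$, so $(g_y,\tilde g_y)$ is independent of $\sigma_y:=u^{\xi Q}e^{\xi h_u(y)}$. We have $\mu(S_y)=\sigma_y^d\,\mu_{g_y}(B_{1/2}(0))$ and $\E[\sigma_y^d]=u^2|y|^{-\gamma^2}$. Under the law weighted by $\sigma_y^d$, the variable $\log\sigma_y$ is Gaussian with mean $q\log u+O(1)$ and variance $O(n)$. Setting $E'_y=E_y\cap\{\ve^{1+3\kappa}\leq\sigma_y\leq\ve^{1+\kappa}\}$, we conclude that
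$$\sum_y\E[\mu(S_y)\one_{E'_y}]\geq2b'$$
for some $b'>0$ and all small $\ve$. Choose $T$ so that $\E[\mu(K\cap\{\fd>T-3\})]\leq b'$. Then the sum remains at least $b'$ if we add the condition $\fd(y)\leq T-2$ to $E'_y$.

On $E'_y$, the functions $\fd$ and $\tilde\fd$ agree on $\partial S_y$, and they oscillate by at most $b\,\ve^{1+\kappa}$ on the cell. Suppose that $\fd(y)\leq T-2$, and that $r$ is within a small fixed multiple of $\ve$ of $\fd(y)$. Then $\psi_\ve(\fd)$ and $\psi_\ve(\tilde\fd)$ lie in $[0.9,1.1]$ on $S_y$, so that $X_y-\tilde X_y\geq\mu(S_y)/3$. Since $\mu(S_y)\geq\ve^{d(1+3\kappa)}/b$ on $E'_y$, integrating over $r$ and summing over $y$ gives \eqref{lower}. \endproof

\begin{proposition}\label{clt}
Let $\psi\in\mathcal S_0$. For every $p$, $\|Z\|_p$ is bounded uniformly in $r\in I$ and $\ve\in(0,1]$. For fixed $r$, the pair $(Z,L_r)$ converges in distribution to $(\sqrt{v(\psi)L_r}\,G,L_r)$, where $G$ is an independent standard normal variable.
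\end{proposition}

\proof Write $v=v(\psi)$. Apply Proposition \ref{stein} to a smooth truncation of $x^{2p-1}$ at $|x|=\ve^{-\kappa}$, with $\kappa$ small. By Proposition \ref{mom} and H\"older's inequality,
$$\E[Z^{2p}]=(2p-1)\,v\,\E[\ov L\,Z^{2p-2}]+o(1)\leq C\,\E[Z^{2p}]^{1-1/p}+o(1).$$
This gives the first assertion. Next, let $F$ be smooth with compact support and set $f_t(x,y)=e^{\II tx+t^2vy/2}F(y)$. By Proposition \ref{stein},
$$\frac{\dd}{\dd t}\,\E[f_t(Z,\ov L)]=\II\,\E[Zf_t(Z,\ov L)]+tv\,\E[\ov L\,f_t(Z,\ov L)]\longrightarrow0,$$
locally uniformly in $t$. So $\E[f_t(Z,\ov L)]\to\E[F(L_r)]$. Replacing $F(y)$ by $e^{-t^2vy/2}F(y)$, we get $\E[e^{\II tZ}F(\ov L)]\to\E[e^{-t^2vL_r/2}F(L_r)]$. Since $\ov L\to L_r$, this completes the proof. \endproof

\proof[Proof of Theorem \ref{main}] We first treat the density $L$ of $\nu$, with $r$ in the interior of $I$. Let $\Phi$ be a finite linear combination of the distributions
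$$\delta_u-\delta_0\ \text{ in case (i)},\qquad\delta'_0-\delta'_u\ \text{ in case (ii)},\qquad\delta_1-2\delta_0+\delta_{-1}\ \text{ in case (iii)}.$$
Then $\Phi$ has order at most $j_0$ and annihilates polynomials of degree less than $j_1$, where $(j_0,j_1)$ is $(0,1)$, $(1,2)$ and $(0,2)$ respectively. In all cases $j_0<H<j_1$. Write $\Phi_\ve F=\langle\Phi,F(r+\ve\,\cdot)\rangle$. We have to study $\ve^{-H}\Phi_\ve L$.

By Proposition \ref{clt}, $\|\Delta_t^{(j)}(r)\|_p\leq Ct^{H-j}$ uniformly in $r\in I$. Taylor's formula then gives
\begin{equation}\label{dyad}
\ve^{-H}\|\Phi_\ve\Delta_{2^k\ve}\|_p\leq C\min\big(2^{k(H-j_0)},2^{k(H-j_1)}\big)\qquad\text{if }2^k\ve\leq1.
\end{equation}
The function $L$ is the sum of these $\Delta_{2^k\ve}$ and of $\chi_t*\nu$, for some $t\in(1,2]$. This last term contributes $O(\ve^{j_1-H})$ to $\ve^{-H}\Phi_\ve L$. By \eqref{dyad}, the terms with $|k|>k_0$ contribute uniformly little in $L^p$ when $k_0$ is large. The terms with $|k|\leq k_0$ add up to the variable $Z$ associated with
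$$\psi=\Phi*(\chi_{2^{-k_0}}-\chi_{2^{k_0+1}})\in\mathcal S_0.$$
We apply Proposition \ref{clt} and let $k_0\to\infty$. This shows that $\ve^{-H}\Phi_\ve L$ converges, jointly with $L_r$, to $\sqrt{L_r}$ times an independent centered Gaussian variable with variance
$$v_*\int_\R|\wh\Phi(\lambda)|^2\,|\lambda|^{-1-2H}\,\dd\lambda.$$
This proves (iii). In cases (i) and (ii), we recognize the spectral representation of fractional Brownian motion with index $H$ and $H-1$ respectively, so the finite-dimensional marginals converge. The constant $\mathfrak s$ is positive by Proposition \ref{pos}. Summing \eqref{dyad} also gives $\|L_x-L_y\|_p\leq C|x-y|^H$ in case (i) and $\|\dot L_x-\dot L_y\|_p\leq C|x-y|^{H-1}$ in case (ii), for every $p$. Tightness follows from Kolmogorov's criterion.

We now pass to the cone, which we couple with $h$ so that the two fields agree on $\D$. Fix $0<r_1<r_2$ and $\eta>0$. By the scale invariance of the cone, we may multiply $r_1$ and $r_2$ by a common small factor. We can thus assume that $D(0,\partial B_{1/2}(0))>r_2$ with probability at least $1-\eta$. We then choose $a$ so small that $\sup_{B_a(0)}\fd<r_1$ with probability at least $1-\eta$, and we take $T>r_2$. On the intersection of these two events, $\Gamma$ and $\nu$ coincide on $(r_1,r_2)$. Since $\eta$ is arbitrary, the convergence in distribution holds for the cone. For the same reason, the regularity obtained in Proposition \ref{mom} holds for $\Gamma$ on $(0,\infty)$. \endproof

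From now on, $L$ is the density of $\Gamma$.

\proof[Proof of Theorem \ref{reg}] We have just seen that $L$ is locally $C^\beta$ for every $\beta<H$. In particular it is $C^1$ if $d>3$. The function $D(0,\cdot)$ is continuous and onto $[0,\infty)$, and $\mu$ has full support. So $\Gamma$ charges every interval, and the open set $\{L>0\}$ is dense.

Let $Y_\ve(r)$ be the left-hand side in Theorem \ref{main}, taken at $u=1$ in cases (i) and (ii). On $\{L_r>0\}$, its limit in distribution has no atom at $0$. Hence, for each $r$, the event that $L_r>0$ and $Y_\ve(r)\to0$ has probability $0$. By Fubini's theorem, a.s.,
\begin{equation}\label{nonzero}
Y_\ve(r)\not\to0\quad\text{for all rational $r$, and for almost all $r$, such that }L_r>0.
\end{equation}
If $L$ is $C^\beta$ on an interval for some $\beta>H$, then $Y_\ve(r)\to0$ at all interior points of this interval. If $d\leq3$ and $L$ is differentiable at $r$, then again $Y_\ve(r)\to0$. The remaining assertions therefore follow from \eqref{nonzero}. \endproof

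\proof[Proof of Corollary \ref{semi}] For $\gamma=\sqrt{8/3}$, $\dot L$ is a semimartingale by \cite[Theorem 3]{LG}. Let $d>3$ with $d\neq4$, and suppose that $\dot L$ is a semimartingale on some interval, in some filtration. We will show that $Y_\ve(r)\to0$ for almost every $r$ in this interval, which contradicts \eqref{nonzero}.

If $d>4$, then $\dot L$ is locally H\"older continuous with an exponent greater than $1/2$. Its quadratic variation vanishes, so it has finite variation and is differentiable almost everywhere. Since $H-1<1$, we get $Y_\ve(r)\to0$ for almost every $r$.

If $d<4$, write the martingale part of $\dot L$ as a time-changed Brownian motion. The time change and the finite variation part are differentiable almost everywhere. So, for almost every $r$, we have $\dot L_{r+\ve}-\dot L_r=O(\ve^\beta)$ for every $\beta<1/2$. Since $H-1<1/2$, we again get $Y_\ve(r)\to0$. \endproof

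\end{document}
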